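\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The configuration space integral and the Kontsevich integral\\ for families of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equality of the configuration space integral and the Kontsevich integral is a statement about $H^0$ of the space of links in $\R^3$. We define the Kontsevich integral in every cohomological degree and prove the equality in all degrees, with no hypothesis on the anomaly. It holds on the space of Morse links and, for long knots, on the whole space.
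\end{abstract}

\section{Introduction}

Poirier \cite{P1} compared the configuration space integral with the Kontsevich integral as link invariants, that is, as cohomology classes of degree zero on the space of links. The configuration space integral is also defined for graphs which are not unitrivalent, and it then gives forms of positive degree. We extend the Kontsevich integral $Z$ to all degrees (Definitions \ref{kont} and \ref{final}) and prove the following theorems. Here $\cD(M)$ is the graph complex of \cite{CCL}, and $I^\beta$ is the configuration space integral corrected by a local counterterm $\beta$ (Definition \ref{counter}).

\begin{theorem}\label{main}
There is a counterterm $\beta$, independent of $M$, with the following properties. The map $I^\beta$ is a chain map from $\cD(M)$ to the de Rham complex of the space of links $M\to\R^3$. For every $k\ge0$ and every cocycle $w\in\cD(M)$ of degree $k$, the Kontsevich integral $Z(w)$ is closed, and $I^\beta(w)$ and $Z(w)$ have the same class in $H^k$ of the space of Morse links.
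\end{theorem}

\begin{theorem}\label{long}
Every compact family of long knots is homotopic to a family of Morse long knots, and the class of $I^\beta(w)$ on the space of long knots is the same for all counterterms. Thus the Kontsevich integral defines classes on the whole space of long knots, and they are the configuration space classes in every degree.
\end{theorem}

For closed components, the Morse condition cannot always be achieved by a deformation (Remark \ref{so3}). For such links we also do not know whether the classes of positive degree depend on $\beta$.

We now give the definitions. Coefficients are complex, and $\R^3=\C\times\R$ has coordinates $(z,t)$. The oriented manifold $M$ consists of finitely many circles and at most one line.

\begin{defn}
A \emph{link} is a smooth embedding $M\to\R^3$ which on the line, outside a compact set, is $x\mapsto(0,cx)$ with $c>0$. A \emph{family} is a smooth map $L:B\times M\to\R^3$ made of links, where $B$ is an oriented manifold and the compact set is locally uniform. It is \emph{tame} if $B$ is analytic and $L$ is, locally on $B$, definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}.
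\end{defn}

Tameness replaces the algebraicity assumed in \cite{P1}. Polynomial approximation, with a fixed definable bump function on the line, makes any compact family tame.

Let $\omega$ be the rotation invariant area form of mass $1$ on $S^2$, also viewed on $\R^3\setminus0$. Let $\chi$ be the function $(1-t)/2$ on $S^2$, and let $A$ be the algebra without unit generated by $\chi$, $d\chi$ and $\omega$.

\begin{defn}
A \emph{diagram} on $M$ is a finite graph with \emph{internal} and \emph{external} vertices. The external vertices are distinct points of $M$, given up to isotopy. Each has a \emph{label}, which is $1$ or an element of $A$. We require that there be no loop and no multiple edge, that internal vertices be at least trivalent, that each component contain an external vertex, and that no isolated vertex have label $1$. Any other graph counts as zero. The vertices are ordered and the edges directed; transposing two vertices or reversing an edge changes the sign.

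Diagrams, taken multilinear in the labels, span a space $\cD_A(M)$. Those with labels $1$ and $\omega$ span $\cD(M)$. A diagram with $e$ edges, $T$ internal vertices and $U$ external vertices has \emph{degree} $2e-3T-U$ plus the degrees of its labels. In $\cD(M)$ its \emph{order} is $e-T$ plus the number of labels $\omega$.
\end{defn}

The diagrams of degree $0$ in $\cD(M)$ are the unitrivalent ones, and their order is what \cite{P1} calls their degree. Vertices are odd symbols, integration over a vertex is an odd operator, and signs written $\pm$ follow from the Koszul rule and the orientations.

\begin{defn}
Let $P$ be a $2$-form on $\R^3\setminus0$ which changes sign under $-\mathrm{id}$. Given a family, put
\[
I_P(\Gamma)=\int\ \bigwedge_eP(z_e,t_e)\wedge\bigwedge_u\ell_u(v_u),\qquad I=I_\omega .
\]
Here $(z_e,t_e)$ is the vector of the edge $e$, $\ell_u$ is the label of $u$, and $v_u$ is the unit tangent at $u$. The integral is along the fibres of the bundle over $B$ of configurations of $\Gamma$, in which the external vertices lie on the link in the prescribed order.
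\end{defn}

\begin{defn}
Let $d_0$ be the sum of three kinds of terms, with the signs of Stokes' formula: contract an edge which has an internal end; merge two consecutive external vertices not joined by an edge, multiplying their labels; differentiate a label. Let $\cG_k$ be the dual of the span of the nonempty diagrams of degree $k$ on $\R$ with all labels $1$, and let $\partial$ be the transpose of $d_0$.

A \emph{block} $\gamma$ of $\Gamma$ is the full subgraph on a nonempty run of consecutive external vertices and some internal vertices. We view it as a graph on $\R$. For $\ell\in A$ and $f\in\cG$ put
\[
D_{\ell\otimes f}\Gamma=\sum_\gamma\pm f(\gamma)\ \Gamma/\gamma .
\]
Here $f$ ignores the labels of $\gamma$, and the vertex which replaces $\gamma$ is labelled by their product with $\ell$.
\end{defn}

We use the following known facts.

\begin{itemize}
\item Under the collapse of subgraphs, these graphs form a differential graded cooperad, which is quasi-isomorphic to the cohomology of the configuration spaces of $\R^3$ \cite{LV}. The complex $\cG$ is the normalised Hochschild complex of the dual operad. In terms of its Gerstenhaber bracket, the cooperad axioms read
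\begin{equation}\label{comm}
[d_0,D_{\ell\otimes f}]=\pm D_{d\ell\otimes f}\pm D_{\ell\otimes\partial f},\qquad
[D_{\ell\otimes f},D_{\ell'\otimes f'}]=\pm D_{\ell\ell'\otimes[f,f']}.
\end{equation}

\item $H_0(\cG)$ is the part of positive order of the algebra $\cA$ of unitrivalent diagrams on a line modulo STU and IHX. This is a polynomial algebra, and a product can be formed by inserting one factor anywhere along the other \cite{BN,Tu}.

\item The forms $I(\Gamma)$ are smooth, and there is an element $\alpha\in\cG_0$, the \emph{anomaly}, such that
\begin{equation}\label{stokes}
d\circ I=I\circ d_\alpha,\qquad d_\alpha=d_0+D_{\omega\otimes\alpha}
\end{equation}
\cite{BT,CCL,Sa}. Indeed, the faces at infinity contribute nothing. A face where three or more vertices collide contributes nothing if the colliding subgraph has an isolated external vertex, an internal vertex of valence at most $2$, or a component without external vertex. Any other such face gives an invariant form of degree $\deg\gamma+2$ on the sphere of tangent directions. This form is zero unless $\deg\gamma=0$, and then it is $\alpha(\gamma)\omega$.
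\end{itemize}

Let $\theta$ be the part of order one of $\alpha$; its value on the chord is $\pm1$. The differential of $\cD(M)$ and $\cD_A(M)$ is
\[
d=d_0+D_{\omega\otimes\theta}.
\]
This is the differential of \cite{CCL} for odd dimensions, where a label $\omega$ is drawn as a small loop.

\begin{defn}\label{counter}
A \emph{counterterm} is an element $\beta\in\cG_1$ with $\pm\partial\beta=\theta-\alpha$, the sign being such that $[d_0,D_{\omega\otimes\beta}]=D_{\omega\otimes(\theta-\alpha)}$. We put $I^\beta=I\circ\exp D_{\omega\otimes\beta}$.
\end{defn}

The operators $D_{\omega\otimes f}$ commute, since $\omega^2=0$. Hence $I^\beta$ is a chain map for every counterterm.

The closest earlier results are the following.

\begin{itemize}
\item In degree $0$, the equality is deduced in \cite{P1} from the relation $[\alpha]=[\theta]$ in $\cA$, announced by Yang \cite{Ya}. Later accounts treat this relation as a conjecture, known in even orders and in orders $3$ and $5$ \cite{P2,Le2}. Lescop \cite{Le1} proved that the two invariants differ by the insertion of the anomaly on every chord. We need this relation, and prove it on the way.

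\item In degree $1$, Mortier \cite{Mo} constructed a Kontsevich integral for paths of long knots, and Sakai \cite{Sa} corrected the anomalous faces for one cocycle of order $3$. We have not compared our normalisation with Mortier's.

\item In all degrees, $I$ is a chain map for knots in $\R^n$ with $n>3$ \cite{CCL}.
\end{itemize}

The idea of stretching the link comes from \cite{P1}. That the holomorphic gauge of Chern--Simons theory leads to Kontsevich's integrand goes back to \cite{FK,LP}; see also \cite{GW}. Our treatment of critical points extends those of Kontsevich \cite{K1} and of Le and Murakami \cite{LM}.

\section{Sketch of the proof}

We use a single propagator, equal to $\omega$ at short distance and to a smoothing of Kontsevich's at long distance. Shrinking the links will give $I$, and stretching them will give $Z$.

\begin{defn}
Fix an even smooth function $\rho$ with support in $[-\frac12,\frac12]$ and integral $1$. Let $P$ be a closed complex $2$-form on $\R^3\setminus0$, odd under $-\mathrm{id}$ and invariant under rotations about the vertical axis, such that
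\[
P=\omega\ \text{ near }0,\qquad
P=\frac{dz}{2\pi iz}\wedge\rho(t)\,dt\ \text{ outside }\{|z|\le1,\ |t|\le1\}.
\]
\end{defn}

Such a form exists. Off the segment $\{z=0,\ |t|\le\frac12\}$ the two expressions are closed and have the same period, so they differ by some $d\eta$. Cut off $\eta$ near the segment and average over the symmetries.

\begin{defn}
A link is \emph{Morse} if $t$ is a Morse function on it. A \emph{branch} is a component of the complement of the critical points. A critical point $p$ has sign $s=+$ if it is a maximum and $s=-$ if it is a minimum. Near $p$ there is a unique oriented coordinate $x$ such that
\[
t=t_p-sx^2,\qquad z=z_p+a_px+O(x^2),\qquad a_p\in\C^*.
\]
A tame Morse family is \emph{regular} if the heights $t_p$ have independent differentials everywhere on $B$.

A \emph{pinned diagram} has an external vertex, called a \emph{pin}, at each critical point. Pins are even, may be isolated, are not integrated over, and are never merged with each other. A label arriving at a pin is replaced by its restriction to the equator, which is a constant. In particular, labels of positive degree give zero there.
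\end{defn}

A compact tame Morse family becomes regular after multiplying its base by a small ball of perturbations of $t$. So regular families carry all the rational homology of the space of Morse links. The precise meaning of Theorem \ref{main} is that, on every regular family, $Z(w)$ is a closed current cohomologous to $I^\beta(w)$. Limits and estimates of currents are understood after pairing with a compactly supported test form.

\begin{prop}\label{pstokes}
The forms $I_P(\Gamma)$ are smooth and $d\circ I_P=I_P\circ d_\alpha$. The same holds for pinned diagrams on Morse families.
\end{prop}

\begin{prop}\label{shrink}
Let $L$ be tame and $\Gamma\in\cD(M)$. As $\lambda\to0$, the form $I_P(\Gamma)$ of the family $\lambda L$ tends to the form $I(\Gamma)$ of $L$.
\end{prop}

Next we describe what is inserted at the critical points.

\begin{defn}
Let $\cF=\mathrm{Hom}(\cD(\R),\Omega(\C^*))$, with differential $\delta\mu=d\circ\mu\mp\mu\circ d$. Let $\one\in\cF$ be $1$ on the empty diagram and $0$ on the others. For a function $F$ of pinned diagrams and a pair $\mu=(\mu^+,\mu^-)$ of elements of $\cF$, put
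\[
F[\mu](\Gamma)=\sum\pm\bigwedge_pa_p^*\mu^{s_p}(\gamma_p)\wedge F\bigl(\Gamma/(\gamma_p)_p\bigr),\qquad\Gamma\in\cD(M).
\]
The sum is over all ways of placing the critical points, in their order, along $\Gamma$. Each $p$ is placed either on a block $\gamma_p$ or between vertices, in which case $\gamma_p$ is empty. The blocks are disjoint and keep their labels, and they are collapsed to the pins.
\end{defn}

By the cooperad axioms, this decomposition is coassociative. It also commutes with $d_0$, and with $D_{\ell\otimes f}$ for $\ell$ of positive degree, when these act as derivations on the blocks and the quotient. So $F[\mu]$ obeys the Leibniz rule. If $F$ is a chain map and $\mu^\pm$ are cycles of degree $0$, then $F[\mu]$ is a chain map, whose homotopy class depends only on the classes of $\mu^\pm$. Clearly $I_P[\one,\one]=I_P$.

\begin{defn}\label{kont}
Let the family be regular and let $r>0$ be small. If the pinned diagram $\Gamma$ is a forest with no internal vertex and with all labels $1$, put
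\[
Z_r(\Gamma)=\int\ \bigwedge_e\ \frac{dz_e}{2\pi iz_e}\wedge\delta_0(t_e)\,dt_e ,
\]
where $\delta_0$ is the Dirac mass and the unpinned vertices avoid the arcs $|x|<r$. Otherwise put $Z_r(\Gamma)=0$.

Let $\Theta=\Theta_s$ be the following operator on functions of diagrams on $\R$, pinned or not. If $\gamma$ is obtained from $\gamma'$ by adding a chord from a new first vertex to a new last vertex, both with label $1$, then $(\Theta F)(\gamma)=\pm F(\gamma')/2\pi i$. Otherwise $(\Theta F)(\gamma)=0$. The sign is the one for which the above integrand of this chord, on the parabola
\[
\Pi_a(x)=(ax,-sx^2),
\]
is $\pm d\log|x|/2\pi i$. Put $\nabla_s=\delta-d\log a\wedge\Theta_s$. A \emph{cap} of sign $s$ is a $\nabla_s$-cycle of degree $0$ in $\cF$ with value $1$ on the empty diagram. For a pair $N=(N^+,N^-)$ put
\[
Z[N]=\lim_{r\to0}Z_r[r^\Theta N].
\]
\end{defn}

The heights of the vertices, pins included, are independent coordinates, so the equations $t_e=0$ of a forest are transverse. Thus $Z_r$ is Kontsevich's iterated integral, with horizontal trees in place of horizontal chords. It is a current because a tree through two pins lives where their heights agree.

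A vertex created by $d_0$, or by $D_{\ell\otimes f}$ with $\ell$ of positive degree, is never an unpinned univalent vertex with label $1$. So $\Theta$ commutes with these operators, and $\nabla_s^2=0$. On any given diagram, $r^\Theta$ is a polynomial in $\log r$.

Let $W^R(\gamma)\in\Omega(\C^*)$ be the integral $I_P$ of a pinned diagram $\gamma$ on the family $(\Pi_a)$, with the external vertices restricted to $|x|\le R$.

\begin{prop}\label{parabola}
On diagrams whose labels are $1$ or of positive degree, there is a limit $W$ with $R^{-\Theta}W^R=W+O(R^{-1/3})$, locally uniformly in $a$ with all derivatives. It satisfies
\[
d\circ W-W\circ d_\alpha=d\log a\wedge\Theta W .
\]
\end{prop}

\begin{prop}\label{anomaly}
We have $[\alpha]=[\theta]$ in $\cA$. Hence counterterms exist.
\end{prop}

\begin{defn}
Fix a counterterm $\beta_0$. A \emph{gauge} is an operator
\[
g=\exp(D_{\omega\otimes\beta_0})\,g_1g_2\cdots,\qquad
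g_n=\exp\bigl([d,D_{\chi\otimes o_n}]\bigr)\exp(D_{\omega\otimes\zeta_n}),
\]
where $o_n\in\cG_0$ and $\zeta_n\in\cG_1$ are cycles of order $n$. Its counterterm is $\beta=\beta_0+\sum\zeta_n$.
\end{defn}

Only finitely many factors act on a given diagram, and $d_\alpha g=gd$. The first factor of $g_n$ is homotopic to the identity. So, for a cocycle $w$, the elements $gw$ and $\exp(D_{\omega\otimes\beta})w$ differ by a $d_\alpha$-boundary. By \eqref{comm},
\begin{equation}\label{En}
[d,D_{\chi\otimes o_n}]=\pm D_{d\chi\otimes o_n}\pm D_{\chi\omega\otimes[\theta,o_n]},
\end{equation}
so every vertex created by $g$ has a label of positive degree.

Given a gauge, let $J=I_P\circ g$. This is a chain map on pinned diagrams. Let $J_\eps$ be its value on the family $S_\eps L$, where
\[
S_\eps(z,t)=(z/\eps,\ t/\eps^2).
\]
This stretching preserves the parabolas $\Pi_a$ and the numbers $a_p$. Finally put
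\[
\Phi_s\mu=(W\circ g)[\mu].
\]
By Proposition \ref{parabola}, $\Phi_s$ is a chain map from $(\cF,\delta)$ to $(\cF,\nabla_s)$. It is the identity plus terms which raise the order, so it is an isomorphism.

\begin{prop}\label{stretch}
On a regular family, the limit $Z[N]$ exists for all $N^\pm\in\cF$. For each diagram there is $\kappa>0$ such that
\[
Z_r[r^\Theta N]=Z[N]+O(r^\kappa),\qquad J_\eps[\mu]=Z_\eps[\Phi\mu]+O(\eps^\kappa).
\]
These estimates remain true if $N$ is a polynomial in $\log r$, or $\mu$ a polynomial in $\log\eps$.
\end{prop}

\begin{prop}\label{compare}
If $N^\pm$ are caps, then $Z[N]$ is a chain map, and $Z[N](w)$ is cohomologous to $J[\Phi^{-1}N](w)$ for every cocycle $w$. In particular, its class depends only on the classes of $N^\pm$.
\end{prop}

It remains to choose the caps. Let $\tau$ be the diagram on $\R$ with one vertex, labelled $\omega$. The chord is the only diagram whose differential contains $\tau$. So there is a unique cap $N_0^-$ of sign $-$ which vanishes on all nonempty diagrams except $\tau$. Its value on $\tau$ is $\pm d\log a/2\pi i$.

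A \emph{hump} is a long knot in a vertical plane with one maximum and one minimum. The \emph{rotating hump} is the family of its rotations about the vertical axis, made regular as above.

\begin{prop}\label{normal}
1) There is a gauge for which $\Phi_-\one-N_0^-$ is a $\nabla_-$-boundary.

2) Up to boundaries, there is exactly one cap $N_0^+$ such that $Z[N_0^+,N_0^-](w)$ is exact on the rotating hump for all cocycles $w$ of positive order. With the gauge of 1), the cap $\Phi_+\one$ has this property.
\end{prop}

\begin{defn}\label{final}
The \emph{Kontsevich integral} is $Z=Z[N_0^+,N_0^-]$.
\end{defn}

This definition involves only the integrals $Z_r$. In degree $0$ it multiplies the preliminary Kontsevich integral, at each maximum, by the inverse of its value on the hump. This is the usual normalisation.

\begin{prop}\label{flex}
1) Every compact family of long knots is homotopic to a tame Morse family whose tangents are never parallel to $\xi=(i,0)$.

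2) Let the base $B$ of such a family be closed of dimension $k$, and let $w$ be a cocycle of degree $k$. Then $\int_BI^\beta(w)$ does not depend on the counterterm $\beta$.
\end{prop}

\medskip
\emph{Conclusion.} Take the gauge of Proposition \ref{normal} and its counterterm $\beta$. Let $w$ be a cocycle. Writing $\sim$ for equality of classes on a regular family, we have
\[
Z(w)\sim Z[\Phi\one](w)\sim J[\one,\one](w)=I_P(gw)\sim I_P\bigl(\exp(D_{\omega\otimes\beta})w\bigr)\sim I^\beta(w).
\]
The first two relations come from Propositions \ref{normal} and \ref{compare}, and the next $\sim$ from Proposition \ref{pstokes}. For the last one, the class on the left is the same for all the families $\lambda L$, and Proposition \ref{shrink} gives its limit. This proves Theorem \ref{main}.

Closed manifolds generate rational homology, so Proposition \ref{flex} now gives Theorem \ref{long}.

In degree $0$ the counterterm acts trivially, and the cocycles are the weight systems satisfying the one-term relation. Proposition \ref{anomaly} gives the dependence on the framing. So the case $k=0$ is the theorem of \cite{P1}, obtained without \cite{Ya}.

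\section{Proofs of the propositions}

\subsection{Two general arguments}

The first lemma concerns the integrand of $I_P$ for an arbitrary graph, with no condition on valences.

\begin{lemma}\label{vanish}
a) The part of top degree in the internal vertices is supported on configurations in which each internal vertex is joined to an external one by a path of edges with $|z_e|\le1$ and $|t_e|\le1$. We call such an external vertex an \emph{anchor} of the internal one.

b) If an internal vertex has valence at most $2$, the integral over the internal vertices is zero.

c) Consider a connected graph on a vertical line, with an external vertex and at least one edge. Its integral over the configurations modulo vertical translation is zero. If its internal vertices are at least trivalent, the integrand itself is zero.
\end{lemma}

\begin{proof}
a) On the support, every edge has $|t_e|\le1$. Let $Q$ be a nonempty set of internal vertices such that all edges leaving $Q$ have $|z_e|>1$. The complex vector field $\sum_{v\in Q}\partial/\partial\bar z_v$ is then in the kernel of every factor. So the part of top degree vanishes.

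b) For valence $0$ or $1$ the degree is too small. For valence $2$ we use Kontsevich's involution \cite{K2}. The map $v\mapsto v'+v''-v$ preserves $P(v-v')\wedge P(v''-v)$ and reverses the orientation.

c) By b) we may assume that the internal vertices are at least trivalent. The degree is then at least $3T+U$, whereas the quotient has dimension $3T+U-1$.
\end{proof}

By c), a component of a diagram whose external vertices all lie on the straight ends of the link has zero integrand. If the component is a single vertex, this holds because the elements of $A$ pull back to zero there. With a), it follows that the top degree part of the integrand of $I_P$ is supported in a bounded region.

The \emph{mass} of a form of top degree is the integral of its absolute value.

\begin{lemma}\label{area}
Consider a definable family of $n$-manifolds, with finitely many definable functions $f=(f_i)$ bounded by $\Lambda\ge1$. Let $\Omega$ be a finite sum of terms $c(f)\,df_{i_1}\wedge\dots\wedge df_{i_n}$, where the $c$ are fixed bounded Lipschitz functions. Then $\Omega$ has mass $O(\Lambda^n)$. Replacing $f$ by definable functions $\tilde f$ with $|f-\tilde f|\le\eta\le1$ changes $\Omega$ by a form of mass $O(\eta\Lambda^n)$.
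\end{lemma}

\begin{proof}
The number of isolated points in the fibres of a definable family of maps is bounded \cite{DM}. The area formula therefore gives
\begin{equation}\label{areaf}
\int|df_1\wedge\dots\wedge df_n|\le C\prod_i\sup|f_i| ,
\end{equation}
with $C$ uniform in the family. This proves the first claim. The difference in the second claim is a sum of terms, each containing $c(f)-c(\tilde f)$ or some $d(f_i-\tilde f_i)$. Apply \eqref{areaf} to each of them.
\end{proof}

All our integrands, multiplied by a test form, are of this kind. For $\omega$ and for the labels, use the components of the unit vector. For $P$, on $|t|\le1$, use in addition $t$ and $\log(1+|(z,t)|)$. For $dz/z$, use $z/|z|$ and $\log|z|$. These functions change by $O(\eta)$ when an edge vector changes by a relative amount $\eta$, provided that $t_e$ is unchanged or the edge has bounded length.

\subsection{The Stokes formula}

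\begin{proof}[Proof of Proposition \ref{pstokes}]
Smoothness follows from the boundedness of the support. Since $P=\omega$ near $0$, the collision faces give the same terms as in \eqref{stokes}. A pin takes part in these faces like any other external vertex. Its tangent is horizontal, which gives the rule for its label.

To see that there is no term at infinity, multiply the integrand $\Omega$ by $\Psi=\prod_v\psi(z_v/R)$. Here $v$ runs over the internal vertices, and $\psi$ has compact support and equals $1$ near $0$. We must show that $\int d\Psi\wedge\Omega\to0$ as $R\to\infty$.

All heights are bounded on the support of $\Omega$. Group the vertices into components for the edges with $|z_e|\le1$. On the support of $d\Psi$, for large $R$, some group $Q$ is at a distance of order $R$ and contains no external vertex. If there were two groups without external vertex, a combination of their vector fields in Lemma \ref{vanish}a) would annihilate both $\Omega$ and $d\Psi$. So all vertices outside $Q$ stay in a bounded region.

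At least three edges leave $Q$. Otherwise the edges inside $Q$ would give a form of degree greater than $3|Q|-3$, which is zero by translation invariance. Each edge leaving $Q$ contributes $O(1/R)$, and so does $d\Psi$. The position of $Q$ ranges over a volume $O(R^2)$. The integral is therefore $O(R^{-2})$.
\end{proof}

\subsection{The shrinking limit}

\begin{proof}[Proof of Proposition \ref{shrink}]
The form $I(\Gamma)$ is the same for $L$ and $\lambda L$. The integrands of $I$ and $I_P$ agree when all vertices lie in a small fixed ball of radius $r_0$ about $0$. We show that, for both integrands, the mass of the other configurations tends to zero.

Let $\Gamma$ have $n$ vertices, and put $\eta=\lambda^{1/(n+2)}$. One of the shells with radii $r_0\eta^{j+1}$ and $r_0\eta^j$, for $0\le j\le n$, contains no vertex. Let $Q\ne\emptyset$ be the set of vertices beyond it. The external vertices of $Q$ lie on the vertical axis, so we may assume that their labels are $1$.

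In each of the $q$ edges leaving $Q$, replace the other end by $0$. By Lemma \ref{area} this costs $O(\eta)$; for $I_P$ we use that the support is bounded uniformly in $\lambda$. If $Q$ has $T$ internal and $U$ external vertices, the edges meeting $Q$ now give a form of degree at least $3T+U+q$ on the $(3T+U)$-dimensional space of configurations of $Q$. This form is zero if $q>0$. It is also zero if $q=0$, since vertical translation is then in its kernel.
\end{proof}

\subsection{The parabola and the anomaly}

\begin{proof}[Proof of Proposition \ref{parabola}]
Consider first one connected component of the diagram. Let $y$ be the maximum of $|x|$ on its external vertices. By Lemma \ref{vanish}a), bounded $y$ corresponds to a compact part of the compactified configuration space. This covers the component of the pin.

For large $y$, every vertex is at bounded distance from one of the two points $\Pi_a(\pm y)$. Give it the coordinates
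\[
\bigl(z\mp a\sqrt{-st},\ \ t+sy^2\bigr).
\]
We obtain a bounded configuration on two copies of the vertical axis, with its extreme external vertex at height $0$. Express the integrand in terms of $d\log y$, $da$, $d\bar a$ and the differentials of these coordinates. It is $\Omega_\infty+O(1/y)$, together with all its derivatives in $a$, where $\Omega_\infty$ is obtained as follows. A label of positive degree is replaced by $0$. An edge within one side gives $P$ of its new vector. An edge which crosses between the sides has $z_e=\pm2ay\,(1+O(1/y))$, and gives
\[
\frac{d\log(ay)}{2\pi i}\wedge\rho(t_e)\,dt_e .
\]
In particular, the component has mass $O(\log R)$ on $y\le R$, and mass $O(R^{-2})$ on $R-C/R\le y\le R$.

With two or more crossing edges, $\Omega_\infty$ is clearly zero. With none, it is zero by Lemma \ref{vanish}c), or because the component is a single labelled vertex. With exactly one, the two sides carry connected graphs. The integral of $\Omega_\infty$ at fixed $(a,y)$ then factors into $\int\rho=1$ and the integrals of these two graphs modulo translation. By Lemma \ref{vanish}c), it vanishes unless the component is a single chord.

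Now apply Stokes' formula to the whole diagram, with parameters $(a,R)$. Besides the faces of Proposition \ref{pstokes}, there are faces where one component has $y=R$. We may discard the part of such a face where another component has $y\ge R-C/R$. On the rest, if $C$ is large enough, the first component lies outside all the others, so the integral is a product. Hence
\[
d\circ W^R-W^R\circ d_\alpha=d\log(aR)\wedge\Theta W^R+O(R^{-1/2}),
\]
where the error is measured in terms of $d\log R$, $da$ and $d\bar a$. The $d\log R$ component says that $R\,\partial_R(R^{-\Theta}W^R)=O(R^{-1/3})$, which gives the limit. The other components give the equation for $W$.
\end{proof}

The unit tangent of $\Pi_a$ runs from pole to pole along the meridian of longitude $\arg a$. So the values of $W[\one]$ on a single vertex are
\begin{equation}\label{single}
\pm1\ \text{ for the label }d\chi,\qquad \pm\frac{d\arg a}{2\pi}\ \text{ for the label }\omega .
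\end{equation}

\begin{proof}[Proof of Proposition \ref{anomaly}]
The values of $W[\one]$ on diagrams of degree $0$ define a function $\nu:\C^*\to\cA$ with constant term $1$. We evaluate the equation of Proposition \ref{parabola} on the $d_0$-cocycles of degree $0$, which are the linear forms on $\cA$.

The term $D_{\omega\otimes\alpha}$ produces an isolated vertex labelled $\omega$. Its coefficient does not depend on the position of this vertex, because the product of $\cA$ does not depend on the place of insertion. The sum over all positions gives the factor \eqref{single}. Also, $\Theta$ acts on $\cA$ as multiplication by $\pm[\theta]/2\pi i$. Thus
\[
d\nu=\Bigl(\pm\frac{d\arg a}{2\pi}\,[\alpha]\pm\frac{d\log a}{2\pi i}\,[\theta]\Bigr)\nu .
\]
The function $\nu$ is invertible, and it is constant on $|a|=1$ because $P$ is invariant under rotations. So $[\alpha]$ has only a part of order one, which is $[\theta]$ by definition.
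\end{proof}

\subsection{The stretching limit}

\begin{proof}[Proof of Proposition \ref{stretch}]
Fix a test form with support so small that the critical points can be numbered and their heights belong to a definable coordinate system $(b',(t_p))$ on $B$. We keep $L$ fixed and pull back the integrand by $S_\eps$. Let $\Gamma$ be a pinned diagram whose labels are $1$ or of positive degree, with at most $n$ unpinned external vertices.

The letter $K$ denotes exponents which depend only on $\Gamma$ and $\dim B$. Fix an integer $m$ larger than these, and define $\sigma_0>\dots>\sigma_{n+1}$ by
\[
\sigma_{j+1}=\sigma_j^m,\qquad\eps=\sigma_{n+1}^m .
\]
For $0\le j\le n$, the $j$-th \emph{layer} is the union, over the critical points, of the sets $\sigma_{j+1}<|x|\le\sigma_j$. We split the integral according to the first layer $k$ which contains no external vertex.

Fix $k$, and write $\sigma=\sigma_k$ and $\sigma'=\sigma_{k+1}$. Call an external vertex \emph{inner} if it has $|x|\le\sigma'$ at some critical point, and \emph{outer} otherwise. The condition defining $k$ bears only on the outer vertices: they avoid $|x|\le\sigma$ and meet each earlier layer. Let $Z^{(k)}$ be the integral of Definition \ref{kont}, taken over the configurations whose unpinned vertices satisfy this condition. We shall prove that
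\begin{equation}\label{fact}
I_P(\Gamma)\big|_{S_\eps L}=\sum_kZ^{(k)}\bigl[W^{\sigma_{k+1}/\eps}\bigr](\Gamma)+O(\eps^\kappa),
\end{equation}
where the blocks in the bracket are those containing the pins. Call an error \emph{negligible} if it is $O(\sigma'\sigma^{-K}|\log\eps|^K)$. By the choice of $m$, such an error is $O(\eps^\kappa)$. Lemma \ref{area} will always be used with $\Lambda=O(|\log\eps|)$.

\smallskip
\emph{Step 1: clusters.} Each internal vertex is within $O(\eps)$ horizontally and $O(\eps^2)$ vertically of an anchor. An external vertex is its own anchor. Call an edge \emph{short} if the anchors of its ends are inner at the same critical point, or outer on the same branch. Call it \emph{long} otherwise.

Every edge has $|t_e|\le\eps^2$, and $|dz/dt|=O(1/\sigma)$ on the outer part of the link. So a short outer edge has length $O(\eps)$. Because the $k$-th layer is empty, a long edge has $|z_e|\ge\mathrm{const}\cdot\sigma$.

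The \emph{critical cluster} of $p$ consists of all vertices with an inner anchor at $p$. The remaining vertices fall into \emph{regular clusters}, which are their components for the short edges. None of this depends on the choice of anchors. The \emph{base point} of a cluster $c$ is its pin, or else its first external vertex. Let $h_c$ be the height of this point.

We treat separately each decomposition into clusters and each choice of branches for the regular clusters. We integrate over the definable set given by the above bounds on the clusters and on the $t_e$. Lemma \ref{vanish}a) still applies after each modification below, so this set always contains the support. We may also keep the $h_c$ in a fixed bounded interval.

\smallskip
\emph{Step 2: the long edges form a forest.} In the factor $dz_e/z_e$ of a long edge, replace $z_e$ by the difference $z_e^0$ of the two base points. The relative change is $O(\sigma'/\sigma)$, so the error is negligible. If the long edges contain a cycle in the graph of clusters, the forms $dz_e^0$ are linearly dependent, and the new integrand is zero. So we may assume that this graph is a forest.

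Suppose that two regular clusters of one tree lie on the same branch. Their heights differ by $O(\sigma'^2)$. We may then replace one base point by the other, with negligible error, and the $dz_e^0$ again become dependent. So we may exclude this case. Finally, a tree cannot contain both $p$ and a regular cluster on a branch ending at $p$, since their heights differ by at least $\sigma^2$.

\smallskip
\emph{Step 3: straightening the clusters.} If a regular cluster lies on the branch $z=z_c(b,t)$, give its vertices the coordinates
\[
\bigl((z-z_c(b,t))/\eps,\ (t-h_c)/\eps^2\bigr).
\]
This defines a configuration $y_c$ on the vertical axis, modulo translation.

At a critical point, put $G_p(u)=z(\operatorname{Re}u)+ia_p\operatorname{Im}u$, where $z(x)$ is the horizontal part of the link. This is a local diffeomorphism of $\C$ with derivative $a_p+O(|u|)$. Give the vertices of the critical cluster the coordinates
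\[
\bigl(G_p^{-1}(z)/\eps,\ (t-t_p)/\eps^2\bigr).
\]
This defines a configuration $y_p$ on $\Pi_1$, which multiplication by $a_p$ carries to $\Pi_{a_p}$.

Replace the stretched vectors of the short edges, and the tangents, by those of these model configurations. The vertical components of the edges are unchanged. The relative changes are $O(\eps/\sigma)$ for regular clusters and $O(\sigma')$ for critical ones. So the error is negligible. A label of positive degree in a regular cluster now gives zero.

\smallskip
\emph{Step 4: separating the variables.} For a long edge from $c$ to $c'$, the difference $t_e-(h_{c'}-h_c)$ is a function of $y=(y_c)$ of size $O(\sigma'^2)$. Since the long edges form a forest, there are functions $\Delta_c(y)=O(\sigma'^2)$ such that
\[
t_e=\tilde h_{c'}-\tilde h_c,\qquad\text{where }\tilde h_c=h_c+\Delta_c(y).
\]
Take $(b',\tilde h,y)$ as coordinates. Here we use that the family is regular, since the $t_p$ are among the $h_c$. Replace $h$ by $\tilde h$ in the test form, in the $a_p$ and in the $z_e^0$. The error is negligible.

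The integrand is now the product of the model forms of the clusters and of a form in $(b',\tilde h)$. The model forms have mass $O(|\log\eps|^K)$ in $y$. The last form consists of the factors $\eps^{-2}\rho(t_e/\eps^2)\,dt_e$ and of a form which is $O(\sigma^{-K})$ in $C^1$.

Apart from conditions on each $y_c$ separately, the domain is defined by inequalities between the heights of vertices of different clusters, up to additive constants. They express the order on $M$ and the conditions on the layers. By Step 2, each of them compares two different trees. Replacing the heights by the corresponding $\tilde h_c$ therefore changes the domain only in slabs of width $O(\sigma'^2)$, transverse to the locus where the long edges are horizontal. This is negligible. For the same reason we may replace $\eps^{-2}\rho(t_e/\eps^2)$ by $\delta_0(t_e)$.

The domain is now a product, and we integrate over $y$. By Lemma \ref{vanish}c), a regular cluster gives zero unless it is a single vertex with label $1$. A critical cluster gives $W^{\sigma'/\eps}$ of its graph, which is zero if this graph is not a diagram. What remains is $Z^{(k)}$ of the quotient. This proves \eqref{fact}.

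\smallskip
\emph{Step 5: the same argument for $Z_r$.} Let $\eps/2\le r\le\eps$. Steps 1--4 apply to $Z_r$, with Lemma \ref{area} used on the submanifold where all edges are horizontal. Regular clusters are now single vertices. After Step 4, an unpinned inner vertex without a short edge gives zero, for reasons of degree. So a critical cluster consists of its pin and of nested horizontal chords in $r\le|x|\le\sigma'$. The integral of $j$ such chords is $(\pm\log(\sigma'/r)/2\pi i)^j/j!$. By coassociativity,
\begin{equation}\label{factZ}
Z_r[N]=\sum_kZ^{(k)}\bigl[(\sigma_{k+1}/r)^\Theta N\bigr]+O(\eps^\kappa).
\end{equation}
Here the forms $a_p^*N(\gamma_p)$ are absorbed in the test form. Polynomials in $\log r$ or $\log\eps$ are allowed, after decreasing $\kappa$. It follows that $Z_r[r^\Theta N]-Z_\eps[\eps^\Theta N]=O(\eps^\kappa)$. Summing over dyadic values of $\eps$ gives the existence of the current $Z[N]$ and the first estimate.

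For the second estimate, apply \eqref{fact} to $g\Gamma$. The gauge commutes with the decomposition into blocks, and $Z^{(k)}\circ g=Z^{(k)}$ because $g$ creates only labelled vertices. Hence
\[
J_\eps[\mu]=\sum_kZ^{(k)}\Bigl[(W^{\sigma_{k+1}/\eps}\circ g)[\mu]\Bigr]+O(\eps^\kappa).
\]
The mass of $Z^{(k)}$ is $O(|\log\eps|^K)$. By Proposition \ref{parabola}, we may therefore replace the inserted element by $(\sigma_{k+1}/\eps)^\Theta\Phi\mu$. Comparison with \eqref{factZ} for $r=\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Proposition \ref{stretch} gives
\[
Z[N]=\lim_{\eps\to0}J_\eps[\Phi^{-1}\eps^\Theta N].
\]
The elements $\Phi^{-1}\eps^\Theta N^\pm$ are $\delta$-cycles. So $Z[N]$ is a limit of chain maps, and is a chain map.

The same proposition gives
\[
J_\eps[\Phi^{-1}N]=Z[\eps^{-\Theta}N]+O(\eps^\kappa).
\]
Evaluate on a cocycle $w$ and pair with a closed test form. The left side does not depend on $\eps$, because $S_\eps L$ is a homotopy of Morse families. The first term on the right is a polynomial in $\log\eps$, with constant term given by $Z[N](w)$. So this polynomial is constant and equals the left side. The claim follows by Poincar\'e duality.
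\end{proof}

\subsection{The normalisation}

\begin{lemma}\label{classes}
Every $\delta$-cycle in $\cF$ of degree $0$ and order $n\ge1$ is homologous to $o+\zeta\,d\arg a$, where $o\in\cG_0$ and $\zeta\in\cG_1$ are cycles, extended by zero on diagrams with a label $\omega$.
\end{lemma}

\begin{proof}
Let $\cE\supset\cG$ be the dual of the part of positive order of $\cD(\R)$. By the K\"unneth formula, it suffices to show that $H_j(\cG)\to H_j(\cE)$ is onto for $j=0$ and $j=1$. For $j=0$ we have $\cG_0=\cE_0$.

A diagram of degree $1$ with a label $\omega$ consists of a unitrivalent diagram and a copy of $\tau$. In $\cE/\cG$, the boundaries allow us to move $\tau$ across any univalent vertex, and to apply STU and IHX to the rest. So putting $\tau$ in front defines a surjection $\cA\to H_1(\cE/\cG)$. Its composite with the connecting map to $H_0(\cG)$ is multiplication by $\pm[\theta]$. This is injective, since $\cA$ is a polynomial algebra. Hence the connecting map is injective, and $H_1(\cG)\to H_1(\cE)$ is onto.
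\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
The operator $\Theta$ raises the order by one. So if two caps agree in orders less than $n$, their difference in order $n$ is a $\delta$-cycle. If this cycle is a $\delta$-boundary, we can make the caps agree in order $n$ by adding a $\nabla$-boundary.

1) Suppose that $g_1,\dots,g_{n-1}$ have been chosen so that $\Phi_-\one$, corrected by a boundary, agrees with $N_0^-$ in orders less than $n$. The factor $g_n$ fixes the diagrams of order less than $n$. On a diagram of order $n$, it can only collapse the whole diagram to one vertex. By \eqref{En} and \eqref{single}, it changes $\Phi_-\one$ in order $n$ by
\[
\pm o_n\pm\zeta_n\,\frac{d\arg a}{2\pi}.
\]
By Lemma \ref{classes}, we can choose $o_n$ and $\zeta_n$ so that the difference from $N_0^-$ in order $n$ is a boundary. We conclude by induction.

2) With this gauge, the chain of relations in the Conclusion of Section 2, from its second term on, shows that $Z[\Phi_+\one,N_0^-](w)\sim I^\beta(w)$. By rotating an isotopy from the hump to the vertical axis, we see that the rotating hump is homotopic to the constant family given by the axis. There, $I$ vanishes on all nonempty diagrams, by translation invariance. So $\Phi_+\one$ has the required property.

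Let two caps with this property agree in orders less than $n$, and let $u$ be their difference in order $n$. On a cocycle $w$ of order $n$, the two integrals of the rotating hump differ by $a_p^*u(w)$, where $p$ is the maximum. The map $a_p:B\to\C^*$ is a homotopy equivalence. So $u(w)$ is exact for every such $w$, which means that $u$ is a $\delta$-boundary. Uniqueness follows by induction.
\end{proof}

\subsection{Long knots}

Part 1) of Proposition \ref{flex} is proved by the corrugations of convex integration. Its first half is a case of the compression theorem \cite{RS}.

\begin{proof}[Proof of Proposition \ref{flex}]
1) We may assume that $L(b,x)=(0,x)$ for large $|x|$. We use the following operation. Let $Y(b,x)$ be a vector field with $\langle Y,L'\rangle>0$. Let $c(b,x,\phi)$ be orthogonal to $Y$, periodic in $\phi$, and compactly supported in $x$. Then, for large $q$, the maps
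\[
L+\frac uq\,c(b,x,qx),\qquad0\le u\le1,
\]
are embeddings. Indeed, their derivatives are bounded, and their scalar products with $Y$ are bounded below by a positive constant. This gives injectivity on intervals of a length independent of $q$. Other pairs of points stay apart, because the perturbation is $O(1/q)$.

The unit tangent of $L$ is homotopic, with compact support, to the constant vertical vector. To see this, use the direction of $L(x+u)-L(x-u)$, which lies in the upper hemisphere for large $u$. Transport $\xi$ back along this homotopy, keeping it orthogonal to the moving vector. We obtain a homotopy of unit fields $X_u$, equal to $\xi$ for large $|x|$, from a field $X_0$ normal to $L$ to $X_1=\xi$.

Suppose that $L'$ is nowhere parallel to $X=X_u$. Write $L'=f\mathbf n+hX$, where $f>0$ and $\mathbf n$ is a unit vector orthogonal to $X$. Put $\mathbf m=X\times\mathbf n$. Apply the operation with
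\[
Y=\mathbf n,\qquad c=\Lambda\sin\phi\ \mathbf m+\tfrac12h\sin2\phi\ X,
\]
where $\Lambda(x)$ has compact support and is large on the support of $h$. The new derivative is
\[
f\mathbf n+\Lambda\cos\phi\ \mathbf m+2h\cos^2\!\phi\ X+O(1/q).
\]
It is as nearly orthogonal to $X$ as we wish. So it is nowhere parallel to any field within an angle $\pi/4$ of $X$. After finitely many such steps, $L'$ is nearly orthogonal to $\xi$.

Now take $X=\xi$, so that $|h|<f$, and apply the operation with
\[
Y=\mathbf n-\xi,\qquad c=\Lambda\bigl(\sin\phi\ (\mathbf n+\xi)-\cos\phi\ \mathbf m\bigr).
\]
Here $\Lambda(x)$ is a constant greater than $2\max f$ on an interval outside which the family is the standard axis. The projection of the new derivative to the vertical plane $\xi^\perp$ is
\[
f\mathbf n+\Lambda(\cos\phi\ \mathbf n+\sin\phi\ \mathbf m)+O(1/q),
\]
which is nonzero on that interval. Moreover, for some phase $\phi_0(b,x)$, we have there
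\[
|t'-\Lambda\cos(\phi-\phi_0)|\le f+O(1/q),\qquad t''/q=-\Lambda\sin(\phi-\phi_0)+O(1/q).
\]
So $t'$ and $t''$ do not vanish together. Outside the interval, the curve does not depend on $b$, and a single small perturbation achieves both conditions. Both conditions are open, so they survive a tame approximation.

2) Multiply the $\xi$-coordinate of the family by $\lambda>0$. This is an isotopy, so it does not change $\int_BI^\beta(w)$. The $\xi$-component of the unit tangent becomes $O(\lambda)$. Near the great circle orthogonal to $\xi$, the form $\omega$ is the product of the differential of this component with a smooth $1$-form. By \eqref{areaf}, $\int_BI(\Gamma)=O(\lambda)$ for every diagram $\Gamma$ with a label $\omega$. Since $\exp(D_{\omega\otimes\beta})w-w$ is a combination of such diagrams,
\[
\int_BI^\beta(w)=\lim_{\lambda\to0}\int_BI(w),
\]
and the right side does not involve $\beta$.
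\end{proof}

\begin{remark}\label{so3}
Part 1) fails for closed knots. Consider the family of all rotations of a knot, parametrised by $S^3$ through $S^3\to SO(3)$. If it were homotopic to a Morse family, the critical points would form a covering of $S^3$, which would have a section. This section is a map $S^3\to S^1$, so it is homotopic to a constant. The unit tangent along it is therefore homotopic to the Hopf map. But this tangent takes its values in the equator, a contradiction.
\end{remark}

\end{document}
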